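\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}

\newcommand{\simfin}{\sim_{\mathrm{fin}}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\old}{\mathrm{old}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Sharp bounds for the finite part]{Sharp bounds for the rank of the finite part of reduced operator $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the rank of the finite part of $K_0(C_r^*G)$ from below by counting conjugacy classes of subexponential growth, and we show that this growth condition is optimal.
Every finitely presented group is a retract of a finitely presented group $G$ in which $n[p_g]=[1]$ holds in $K_0(C_r^*G)$ for each element $g$ of finite order $n$.
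Thus the finite part can have rank one for the reduced $C^*$-algebra and infinite rank for the maximal one.
This answers two questions of Weinberger and Yu in the negative. It also gives finitely presented groups whose reduced Baum--Connes assembly map is not rationally injective.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to determine how slowly the conjugacy class of a torsion element of $G$ must grow for the element to be detected in $K_0(C_r^*G)$. Polynomial growth is known to be enough. We show that subexponential growth is enough, and that no exponential bound is. Without a growth condition, all the torsion of a finitely presented group can become invisible.

Weinberger and Yu \cite{WY} introduced the finite part in order to estimate the structure group $S(M)$ of a manifold and its group $P(M)$ of positive scalar curvature metrics. An element $g\in G$ of finite order $n$ gives a projection
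$$p_g=\frac{1+g+\cdots+g^{n-1}}{n}\in\mathbb{C}G.$$
The classes $[p_g]$, with $g=1$ allowed, generate subgroups $K_0^{fin}(C^*G)$ and $K_0^{fin}(C_r^*G)$ of the $K_0$-groups of the maximal and the reduced $C^*$-algebra. Let $G^{fin}$ be the set of elements of finite order, and write $g\simfin h$ if $\langle g\rangle$ and $\langle h\rangle$ are conjugate. Let $\mathcal F_G$ be the number of equivalence classes. For finitely generated $G$, let $\mathcal F_G^{pol}$ be the number of those that contain an element whose conjugacy class grows polynomially. Samurka\c{s} \cite[Theorem 1.7]{Sa} proved that
\begin{equation}\label{known}
\mathcal F_G^{pol}\le\rank K_0^{fin}(C_r^*G)\le\rank K_0^{fin}(C^*G)\le\mathcal F_G .
\end{equation}
This improved a result of Gong \cite{Gong}; see also \cite{XY}, and \cite{Pu} for hyperbolic groups.

One would like to remove the growth condition. The last two inequalities in \eqref{known} are equalities whenever the reduced Baum--Connes assembly map \cite{BCH} is rationally injective. For an arbitrary group, \cite[Theorem 2.3]{WY} shows two things about $K_0(C^*G)$. First, $[p_g]$ and $[p_h]$ are linearly independent if $g$ and $h$ have different orders. Second, for $g\ne1$, no nonzero multiple of $[p_g]$ is in the image of the assembly map
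$$\mu:K_0^G(EG)\rightarrow K_0(C^*G).$$
Weinberger and Yu left open whether these two statements hold for $C_r^*G$.

A recent preprint of OpenAI \cite{OA1} gives a finitely generated group for which reduced assembly is not rationally injective. That group is torsion-free, and the class that vanishes is the Bott class of a subgroup $\mathbb Z^2$. So it does not bear on the finite part. The preprint does not obtain a finitely presented example.

We now state our results. Let $C(h)$ be the conjugacy class of $h$, and let $B_r$ be the ball of radius $r$ for a word length on $G$.

\begin{Def}
For a finitely generated group $G$, put
$$G^{sub}:=\Big\{h\in G:\ \liminf_{r\to\infty}\frac1r\log|C(h)\cap B_r|=0\Big\},\qquad
\mathcal F_G^{sub}:=|(G^{sub}\cap G^{fin})/_{\simfin}|.$$
\end{Def}

These do not depend on the generating set, and $\mathcal F_G^{pol}\le\mathcal F_G^{sub}$. Let $\mu_r$ be the composition of $\mu$ with the map to $K_0(C_r^*G)$.

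\begin{Th}\label{sub}
Let $G$ be finitely generated, and let $g_1,\dots,g_s\in G^{sub}\cap G^{fin}$ be pairwise inequivalent. Then $[p_{g_1}],\dots,[p_{g_s}]$ are linearly independent in $K_0(C_r^*G)$. If no $g_i$ is the identity, their span meets the image of $\mu_r$ only in $0$. In particular,
$$\mathcal F_G^{sub}\le\rank K_0^{fin}(C_r^*G).$$
\end{Th}

The identity must be excluded from the second assertion, here and in \cite{Sa}, because $[1]$ is in the image of $\mu$.

The main results of the paper go in the opposite direction.

\begin{Th}\label{main}
For every $n\ge2$ there is a finitely generated group $G_n$ with an element $a$ of order $n$ such that
$$n[p_a]=[1]\quad\text{in }K_0(C_r^*G_n).$$
The group $G_n$ retracts onto $\langle a\rangle$, and its relations can be recursively enumerated, uniformly in $n$.
\end{Th}

\begin{Th}\label{fp}
Every finitely presented group is a retract of a finitely presented group $G$ such that
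$$\operatorname{order}(g)\cdot[p_g]=[1]\quad\text{in }K_0(C_r^*G)\quad\text{for all }g\in G^{fin}.$$
\end{Th}

Since $[1]$ is in the image of $\mu_r$, both questions of Weinberger and Yu have a negative answer. We also get the following.

\begin{Cor}\label{cons}
\begin{enumerate}
\item There is a finitely presented group $G$ with
$$\mathcal F_G^{sub}=\rank K_0^{fin}(C_r^*G)=1,\qquad \rank K_0^{fin}(C^*G)=\mathcal F_G=\infty.$$
\item There is a finitely generated group $G$ with an involution $a$ such that $2[p_a]=[1]$ in $K_0(C_r^*G)$ and such that, for every $\epsilon>0$, some finite generating set gives $|C(a)\cap B_r|\le(1+\epsilon)^r$ for all large $r$.
\item The reduced Baum--Connes assembly map fails to be rationally injective for every countable group that contains some $G_n$. In particular it fails for a finitely presented group.
\end{enumerate}
\end{Cor}

By (2), the growth condition in Theorem \ref{sub} is optimal. We do not settle \cite[Conjecture 1.1]{WY}, which concerns the maximal $C^*$-algebra. Our norm estimates are specific to the regular representation.

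Theorem \ref{main} is proved by an Eilenberg swindle. Let $a$ act by a scalar of order $n$ on an increasing sequence of finite vector spaces $W_k$, and let $P_k$ be the averaging projection of $W_k$. The nontrivial characters of $W_k$ are permuted freely by $a$. So the difference of two spectral projections of $a$ keeps its $K$-theory class when it is multiplied by $P_k$. We spread each $P_k$ over an expander inside a group. The shift from $k$ to $k+1$ is then close to a matrix over the group algebra, and it carries the difference to infinity.

Several ideas are borrowed. Labelled expanders in groups are due to Gromov \cite{Gro} and Osajda \cite{Os}, and their use against the Baum--Connes conjecture goes back to \cite{HLS}. A swindle along an infinite layered graph appears in \cite{OA1}, as does the splitting of a Cayley graph into disjoint parts of sheets and a forest. The coupling of expanders with linear codes comes from \cite{OA2} and from Yu's extension of it \cite{Yu}. There the codes are glued into an abelian normal subgroup. That cannot work for Theorem \ref{main}: the quotient by this subgroup would be continuous on reduced $C^*$-algebras and would make $a$ central. We glue the codes freely instead, and the resulting freeness (Lemma \ref{free}) supplies the key norm estimate. We use no result from these three preprints.

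The remaining sections are as follows.
\begin{itemize}
\item Section 2 proves Theorem \ref{sub} and applies it to $S(M)$ and $P(M)$.
\item Section 3 builds a labelled graph and attaches vectors to its vertices.
\item Section 4 defines the groups $G_n$ and studies their geometry.
\item Section 5 proves Theorem \ref{main}.
\item Section 6 proves Theorem \ref{fp} and Corollary \ref{cons}.
\end{itemize}

\section{Proof of Theorem \ref{sub} and applications}

As in \cite{Gong,Sa}, we extend the traces $\tau_h(x)=\sum_{g\in C(h)}x(g)$ to a smooth subalgebra of $C_r^*G$. We use exponential decay, which is also what makes delocalized eta invariants converge in \cite{CWXY}.

For $t>0$, let $\mathcal A_t$ consist of the sums $x=\sum_{j\ge0}x_j$ in $C_r^*G$ with $x_j$ supported in $B_j$ and $\sum e^{tj}\|x_j\|<\infty$. The infimum of these sums is a Banach algebra norm $\|x\|_t$. Put $\mathcal A=\bigcup_{t>0}\mathcal A_t$.

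\begin{Lemma}
The inclusion induces an isomorphism $K_0(\mathcal A)\cong K_0(C_r^*G)$.
\end{Lemma}

\begin{proof}
Merging the terms with $j\le r$ gives
$$\|x\|_t\le e^{tr}\Big\|\sum_{j\le r}x_j\Big\|+\sum_{j>r}e^{tj}\|x_j\|.$$
Hence $\limsup_{t\to0}\|x\|_t\le\|x\|$ for $x\in\mathcal A$. Suppose $y\in\mathcal A$ is invertible in $C_r^*G$, and choose $z\in\mathbb CG$ with $\|1-zy\|<1$. The Neumann series shows that $y^{-1}=(zy)^{-1}z$ lies in $\mathcal A_t$ for small $t$. By compactness, a contour that avoids the spectrum of an element of $\mathcal A$ lies in its resolvent set in a single $\mathcal A_t$. So the dense subalgebra $\mathcal A$ is closed under holomorphic functional calculus. The same argument applies to matrices.
\end{proof}

The extended traces need not be continuous, and this is why a lower limit suffices.

\begin{Lemma}
For $h\in G^{sub}$ there is a trace $\widetilde\tau_h$ on $\mathcal A$ that agrees with $\tau_h$ on $\mathcal A\cap\ell^1G$. If $h\neq1$, it vanishes on the image of $\mu_r$.
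\end{Lemma}

\begin{proof}
Put $\tau_{h,r}(x)=\sum_{g\in C(h)\cap B_r}x(g)$. Then $|\tau_{h,r}(x)|\le|C(h)\cap B_r|^{1/2}\|x\|$. Choose $r_i\to\infty$ with $\log|C(h)\cap B_{r_i}|=o(r_i)$. Given $x,y\in\mathcal A$, there are $x',y'$ supported in $B_{r/2}$ whose distances to $x,y$ are exponentially small in $r$. We have $\tau_{h,r}(x'y'-y'x')=\tau_h(x'y'-y'x')=0$, so $\tau_{h,r_i}(xy-yx)\to0$. Extend the limit to a linear functional on the space of all complex sequences, and let $\widetilde\tau_h(x)$ be its value on $(\tau_{h,r_i}(x))_i$. This is the required trace.

A class in the image of $\mu_r$ is the index of an invariant elliptic operator on a $G$-cover of a closed manifold. A parametrix represents it as $[P+R]-[P]$, where $P$ is a scalar idempotent matrix and $R$ is an invariant smoothing operator of arbitrarily small propagation \cite{CM}. Using a fundamental domain, write $R$ as a finite sum $\sum R_g\,g$ with trace class coefficients. Small propagation gives $\operatorname{Tr}R_g=0$ for $g\ne1$.

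Let $\mathcal B$ be the Banach algebra of sums $\sum R_g\,g$ with $\sum e^{|g|}\|R_g\|_1<\infty$. Let $\mathcal B_0\subseteq\mathcal A\cap\ell^1G$ be the same algebra with scalar coefficients. The union of the matrix algebras over $\mathcal B_0$ is dense in $\mathcal B$, so our class in $K_0(\mathcal B)$ comes from $K_0(\mathcal B_0)$. The trace $\tau_h\otimes\operatorname{Tr}$ is continuous on $\mathcal B$ and restricts to $\tau_h$ on $\mathcal B_0$. So $\widetilde\tau_h$ takes the value $\sum_{g\in C(h)}\operatorname{Tr}R_g=0$ on the class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sub}]
We use the triangularity argument of \cite{WY,Sa}. Let $z=\sum c_i[p_{g_i}]$ be a nontrivial combination. Among the $g_i$ with $c_i\ne0$, let $g_j$ have the largest order. No power of another such $g_i$ is conjugate to $g_j$, and $\tau_{g_j}(p_{g_j})>0$. Hence $\widetilde\tau_{g_j}(z)\ne0$. So $z\ne0$, and $z$ is not in the image of $\mu_r$ if $g_j\neq1$.
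\end{proof}

\subsection{Applications}
The conclusions of Theorem \ref{sub} pass to $C^*G$ and $\mu$. So $\mathcal F_G^{sub}$ can replace $\mathcal F_G^{pol}$ in the deduction of \cite[Corollaries 4.2 and 4.4]{Sa} from the theorems of Weinberger and Yu.

\begin{Cor}
Let $M$ be a closed manifold with fundamental group $G$.
\begin{enumerate}
\item If $M$ is oriented of dimension $4k-1\ge7$, then $\rank S(M)\ge\mathcal F_G^{sub}-1$.
\item If $M$ is spin, has a metric of positive scalar curvature, and has odd dimension at least $5$, then $\rank P(M)\ge\mathcal F_G^{sub}-1$. In dimensions $4k-1\geq 7$ we have $\rank P(M)\ge\mathcal F_G^{sub}$.
\end{enumerate}
\end{Cor}

\section{Expanders, Labels, and Vectors}

Our constructions are random, but Theorem \ref{fp} needs them to be computable. The method of conditional expectations provides this.

\begin{Lemma}\label{derand}
Consider a sequence of independent random variables, uniform on computable finite sets. For $k\ge k_0$, let $\mathcal E_k$ be an event that is decided effectively from a computable finite set of the variables. Suppose that $\mathbb P(\mathcal E_k)\le Ck^{-2}$ and $\sum_{k\ge k_0}Ck^{-2}<1$. Then one can compute an outcome that lies in no $\mathcal E_k$.
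\end{Lemma}

\begin{proof}
Fix the variables one at a time, keeping the sum of the conditional probabilities of the $\mathcal E_k$ below $1$. A suitable value exists by averaging. It can be found because the tail bound makes each of these sums a computable real number. If some $\mathcal E_k$ occurred, its conditional probability would be $1$ at a finite stage.
\end{proof}

\subsection{The Labelled Graph}
Fix $d>10^8$ such that $d-1$ is a prime congruent to $1$ modulo $4$, and put $\delta=2/\sqrt d$.

Let $r\equiv1\pmod4$ be a large prime modulo which $d-1$ is not a square. Lubotzky, Phillips and Sarnak \cite{LPS} construct a connected $d$-regular bipartite graph with $r(r^2-1)/2$ vertices on each side. Its girth is at least $4\log_{d-1}r-\log_{d-1}4$, and its eigenvalues other than $\pm d$ have modulus at most $2\sqrt{d-1}$.

Let $\Theta_k$ be this graph for the least such $r\ge k$. Call its sides $L_k$ and $R_k$, orient its edges from $L_k$ to $R_k$, and put $n_k=|L_k|$. The prime number theorem for progressions gives $n_k\sim k^3/2$. The adjacency matrix $A_k:\ell^2L_k\to\ell^2R_k$ satisfies
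\begin{equation}\label{mix}
\Big\|\frac1dA_k-\frac1{n_k}\one_{R_k}\one_{L_k}^*\Big\|\le\delta,
\end{equation}
where $\one_X$ is the indicator function of $X$. Put
$$\ell_k=\Big\lceil\frac{\log k}{1000\log d}\Big\rceil .$$
We only use indices $k\ge k_0$, where $k_0$ is large in terms of $d$. For such $k$, the girth of $\Theta_k$ exceeds $100\ell_{k+1}$, and
\begin{equation}\label{ball}
\text{a ball of radius $100\ell_{k+1}$ in a graph of degree $\le2d$ has at most $k^{1/4}$ vertices.}
\end{equation}

In a labelled oriented graph, an edge traversed backwards has the inverse label. A path is \emph{reduced} if it does not backtrack. A \emph{piece} is a reduced path whose label can also be read from a different starting vertex.

\begin{Prop}\label{graph}
For large $k_0$ there is a computable connected oriented graph $Y$, labelled by a finite set $S$, with vertex set $\bigsqcup_{k\ge k_0}X_k$ and the following properties. We call $k$ the level of a vertex in $X_k$.
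\begin{enumerate}
\item[(Y1)] Every edge goes from some $X_k$ to $X_{k+1}$. For each $k$, these edges form the subgraph of $\Theta_k$ induced on sets $L_k'\subseteq L_k$ and $R_k'\subseteq R_k$, each of size at least $(1-2\delta)n_k$. Also $|X_k|,|X_{k+1}|\le(1+\delta)n_k$.
\item[(Y2)] Every cycle through a vertex of level $k$ is longer than $100\ell_k$.
\item[(Y3)] Each label has a direction in $\{1,\dots,d\}$. The edges leaving a vertex have distinct directions, and so do the edges entering it.
\item[(Y4)] Put $c(v)=v$ for $v\in X_{k_0}$ and $c(v)=*$ otherwise. The label $s$ of an edge determines the value $c(s)$ of $c$ at its initial vertex.
\item[(Y5)] A piece that starts at level $k$ is shorter than $\ell_k$.
\end{enumerate}
\end{Prop}

\begin{proof}
\emph{Gluing.} Start with $\Theta_{k_0}$. At stage $k>k_0$, add a disjoint copy of $\Theta_k$. Then identify vertices of $R_{k-1}$ with vertices of $L_k$, one pair at a time. Use each vertex at most once, and only use pairs whose current distance exceeds $100\ell_{k+1}$. Since $n_{k-1}\le n_k$, \eqref{ball} lets us continue until at most $k^{1/4}$ vertices of $R_{k-1}$ are unmatched.

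Call the resulting infinite graph $\widehat Y$. Its levels are $\widehat X_{k_0}=L_{k_0}$ and $\widehat X_k=R_{k-1}\cup L_k$, so $|\widehat X_k|\le n_k+k^{1/4}\le k^3$. Every cycle created at stage $k$ is longer than $100\ell_{k+1}$. This gives (Y2).

\emph{Labelling.} Choose a proper edge colouring of each $\Theta_k$ with $d$ colours, and take these as the directions. Give each edge an independent uniform symbol from $\{1,\dots,m\}$, where $m=d^{30000}$. The label of an edge consists of its direction, its symbol, and the value of $c$ at its initial vertex. Then (Y3) and (Y4) hold.

Let $v\in\widehat X_k$ and $v'\in\widehat X_l$ be distinct, with $k\le l$. Say that they \emph{clash} if some reduced paths of length $\ell_k$ starting at $v$ and $v'$ have the same label. By (Y2), such paths are simple. If their directions and orientations agree, then by (Y3) their $i$-th edges are distinct for every $i$. Equality of the labels then imposes $\ell_k$ equations between distinct symbols, and each symbol occurs in at most two of them. These equations have rank at least $\ell_k/2$. So the probability of a clash is at most
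$$\big((2d)^2m^{-1/2}\big)^{\ell_k}\le k^{-10}.$$
For fixed $k$, the probability of any clash with $k\le l\le2k$ is therefore $O(k^{-3})$.

Call $v'\in\widehat X_l$ \emph{bad} if it clashes with a vertex of level less than $l/2$. Condition on the symbols of the edges at levels up to $l/2+\ell_l$. The paths from $v'$ that matter use none of these edges. So $v'$ is bad with conditional probability at most $\sum_{k\ge k_0}k^3k^{-10}\le\delta/8$. This event depends only on the symbols within distance $\ell_l$ of $v'$. By \eqref{ball}, the number of bad vertices of level $l$ has conditional mean at most $\delta n_l/4$ and conditional variance at most $l^{13/4}$. By Chebyshev's inequality, it exceeds $\delta n_l/2$ with probability $O(l^{-2})$.

Lemma \ref{derand} now gives a computable labelling with no clashes for $l\le2k$ and with at most $\delta n_l/2$ bad vertices at each level $l$.

\emph{Pruning.} Delete the bad vertices. Each side of $\Theta_k$ loses at most $\delta n_k$ vertices. By \eqref{mix}, a subset of $L_k$ and a subset of $R_k$ are joined by an edge if both have more than $\delta n_k$ elements. Hence, whenever the components of the remainder of $\Theta_k$ are divided into two groups, one group has at most $\delta n_k$ vertices on each side. It follows that one component $\Theta_k'$ misses at most $2\delta n_k$ vertices on each side of $\Theta_k$.

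Let $Y$ be the union of the $\Theta'_k$, and let $S$ be the set of labels used in $Y$. Consecutive graphs $\Theta_k'$ share vertices, so $Y$ is connected, and (Y1) holds. No two vertices of $Y$ clash. Since $\ell_k$ is nondecreasing, this gives (Y5).
\end{proof}

For $v\in X_k$, let $D(v)$ be the ball of radius $10\ell_k$ about $v$ in $Y$. Within distance $10\ell_k+1$ of $v$, every level $j$ satisfies $k/2\le j\le2k$, so $\ell_k/2\le\ell_j\le2\ell_k$. From (Y2), (Y5) and \eqref{ball} we get:
\begin{enumerate}
\item[(D1)] The ball of radius $10\ell_k+1$ about $v$ induces a tree.
\item[(D2)] A concatenation of at most four pieces that starts at $v$ stays in $D(v)$.
\item[(D3)] $|D(v)|\le k^{1/4}$. In particular, $|D(v)|\le\delta n_j$ if $D(v)$ meets $X_j\cup X_{j+1}$.
\end{enumerate}

\subsection{The Vectors}
Let $q$ be a prime. Let $W$ be the $\mathbb F_q$-vector space with basis $b_1,b_2,\dots$, and let $W_k$ be the span of $b_1,\dots,b_k$. It is important that the threshold for $k_0$ in the next lemma does not depend on $q$.

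\begin{Lemma}\label{vectors}
Let $k_0$ be large. For every prime $q\ge4^{2/\delta}$ one can compute vectors
$$w_v^-\in W_k,\qquad w_v^+\in b_{k+1}+W_k\qquad(v\in X_k,\ k\ge k_0)$$
with the following properties.
\begin{enumerate}
\item[(W1)] For each $v$, the $2|D(v)|$ vectors $w_y^\pm$ with $y\in D(v)$ are linearly independent.
\item[(W2)] If a linear functional $\omega$ is nonzero on $W_{k+1}$, then $\omega(w_v^+)=0$ for at most $\delta n_k$ vertices $v\in X_k$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose the vectors independently and uniformly. For $v\in X_k$, (W1) involves at most $2k^{1/4}$ vectors. Each is uniform on an affine space of dimension at least $k/2$. So (W1) fails at level $k$ with probability at most $k^3\cdot2k^{1/4}q^{2k^{1/4}-k/2}$.

In (W2), if $\omega$ vanishes on $W_k$, then $\omega(w_v^+)$ is never zero. Otherwise the values $\omega(w_v^+)$ are independent and uniform. So (W2) fails at level $k$ with probability at most
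$$q^{k+1}2^{2n_k}q^{-\delta n_k}\le q^{k+1-\delta n_k/2}.$$
Both bounds are below $k^{-2}$ for large $k$, uniformly in $q$. Apply Lemma \ref{derand}.
\end{proof}

We now fix $k_0$, and with it $Y$ and $S$. Given $n\ge2$, let $q$ be the least prime with
$$q\equiv1\pmod n,\qquad q\ge\max\{4^{2/\delta},\,4|S|^2\},$$
and fix vectors as in Lemma \ref{vectors}.

\section{Sheets and the Groups $G_n$}

\subsection{Sheets}
Let $\Gamma$ be the group with generators $S$ whose relators are the labels of the closed paths in $Y$. Let $\mathcal X$ be its Cayley graph, with an edge from $x$ to $xs$ for each $s\in S$. Fix a label-preserving map $f:Y\to\mathcal X$. The \emph{sheets} are the translates $\gamma f(Y)$, and we regard sheets with different $\gamma\in\Gamma$ as different. Every edge of $\mathcal X$ lies in a sheet.

By (Y2) and (Y5), a piece that lies on a simple cycle $\Sigma$ is shorter than $|\Sigma|/100$. With (Y3), this is the graphical small cancellation condition $C'(1/100)$. We use Greendlinger's lemma for such presentations, which follows from the graphical van Kampen lemma \cite[Section 2]{Gru} as in \cite[Chapter V]{LS}:

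\begin{quote}
\emph{A nonempty freely reduced word that is trivial in $\Gamma$ has a subword which labels a subpath of a simple cycle $\Sigma$ of $Y$ and is longer than $0.97|\Sigma|$.}
\end{quote}

We apply it to polygons whose sides lie in sheets.

\begin{Lemma}\label{polygon}
Let $Z_1,\dots,Z_t$ be distinct sheets such that no sheet meets more than ten of them. Let $\pi_i$ be the image in $Z_i$ of a geodesic of $Y$. If $\pi_1\cdots\pi_t$ is a closed path, then it reduces to a point by cancelling backtracks.
\end{Lemma}

\begin{proof}
Otherwise the reduced path has a subpath of length more than $0.97|\Sigma|$ that runs along the image of a simple cycle $\Sigma$ in some sheet $Z$. This subpath is a concatenation of at most ten paths $u_i$, where $u_i$ is a subpath of $\pi_i$ and the indices are distinct. Each $u_i$ has one lift to $Y$ through $Z$ and one through $Z_i$. If the lifts differ, then $u_i$ is a piece and $|u_i|<|\Sigma|/100$. If they agree, then $Z_i=Z$, which happens for at most one $i$. In that case $u_i$ is a geodesic, so $|u_i|\le|\Sigma|/2$. The total length is at most $0.6|\Sigma|$, a contradiction.
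\end{proof}

The case $t=1$ shows that $f$ is injective. From now on we identify each sheet with $Y$. The case $t=2$ shows that two vertices of $Z\cap Z'$, for $Z\ne Z'$, are joined by a piece in $Z\cap Z'$. It also shows that an edge of $\mathcal X$ with both ends in a sheet belongs to that sheet.

Call $x$ and $x'$ \emph{rivals at $o$} if, for two distinct labels $s,s'$ of the same direction, either $(x,x')=(os,os')$ or $(x,x')=(os^{-1},os'^{-1})$.

\begin{Lemma}\label{rivals}
No sheet contains two rivals.
\end{Lemma}

\begin{proof}
Suppose $x,x'\in Z$. By (Y3), no sheet contains both of the edges that join $o$ to $x$ and $x'$. Hence $o\notin Z$, and these edges lie in two distinct sheets other than $Z$. Lemma \ref{polygon} with $t=3$ forces the geodesic of $Z$ from $x$ to $x'$ to pass through $o$. This is a contradiction.
\end{proof}

Fix a vertex $o$ of $\mathcal X$. The \emph{depth} of a sheet $Z$ is the least $j$ for which there is a chain of sheets $Z_0,\dots,Z_j=Z$ with $o\in Z_0$ and with consecutive sheets meeting. The next lemma is a form of the projection property of systolic complexes; compare \cite{OP} and the overlap estimates in \cite{Yu}.

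\begin{Lemma}\label{proj}
Let $Z$ have depth $j\ge1$.
\begin{enumerate}
\item If $U$ and $U'$ have depth $j-1$ and meet $Z$, then $U\cap U'\cap Z\ne\emptyset$.
\item If $Z'\ne Z$ has depth $j$ and meets $Z$, then $Z\cap Z'$ meets a sheet of depth $j-1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In (1) we may assume $U\ne U'$. Take shortest chains to $U$ and $U'$ in case (1), and to $Z$ and $Z'$ in case (2). If the chains share a sheet, discard everything before the last shared one. If not, join them at $o$. In case (1), add $Z$. This gives a cyclic sequence of distinct sheets in which consecutive sheets meet and each depth occurs at most twice. Any sheet meets at most six of them.

Choose a vertex in each consecutive intersection, and join these vertices by geodesics in the sheets. By Lemma \ref{polygon}, the resulting closed path lifts to a closed path in the universal covering tree of $\mathcal X$. Let $\mathsf T_Z$ be the lift of the side in $Z$, and similarly for the other sheets. Recall that pairwise intersecting subtrees of a tree have a common vertex.

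In case (2), apply this to $\mathsf T_Z$, $\mathsf T_{Z'}$ and the rest of the closed path. The rest lies over sheets of depth less than $j$, so the claim follows.

In case (1), let $\mathsf T$ be the part of the closed path that remains after the sides in $U$, $Z$ and $U'$. It lies over sheets of depth at most $j-2$, or over $o$ if $j=1$. So it is disjoint from $\mathsf T_Z$. If $\mathsf T_U$ and $\mathsf T_{U'}$ were disjoint, the arc between them would lie in both $\mathsf T$ and $\mathsf T_Z$. So they meet, and $\mathsf T_U$, $\mathsf T_{U'}$, $\mathsf T_Z$ have a common vertex.
\end{proof}

Well-order the sheets so that depth is nondecreasing. If $Z$ has depth $0$, put $v_Z=o$. Otherwise let $v_Z$ be a vertex of $Z$ that lies in a sheet of smaller depth. Put $D_Z=D(v_Z)\subseteq Z$, and define subgraphs
$$Z^{\old}=\{v_Z\}\cup\bigcup_{Z'<Z}(Z\cap Z'),\qquad
Z^-=\{v_Z\}\cup\bigcup_{\substack{Z'\ne Z\\ \operatorname{depth}Z'\le\operatorname{depth}Z}}(Z\cap Z').$$
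The vertices of $Z$ outside $Z^{\old}$ are called \emph{new} in $Z$. Each vertex other than $o$ is new in exactly one sheet, namely the first one that contains it.

\begin{Lemma}\label{shell}
\begin{enumerate}
\item $Z^{\old}$ is connected, and $Z^{\old}\subseteq Z^-\subseteq D_Z$. If $Z'\ne Z$ and $Z\cap Z'$ meets $Z^-$, then $Z\cap Z'\subseteq D_Z$.
\item Call an edge of $\mathcal X$ \emph{inner} if both its ends are new in the same sheet. To every other edge one can assign one of its ends, its \emph{child}, so that no vertex is the child of two edges.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) By Lemma \ref{proj}, a vertex of $Z\cap Z'$ with $Z'\neq Z$ and $\operatorname{depth}Z'\le\operatorname{depth}Z$ is joined to $v_Z$ by at most three pieces. Each of them lies in $Z'$ or in a sheet of smaller depth than $Z$. At depth $0$, one piece in $Z'$ is enough. So $Z^{\old}$ is connected, and the inclusions follow from (D2).

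(2) Let $Z$ be the first sheet that contains the edge. If both ends were in $Z^{\old}$, then by (1) and (D1) the edge would lie in $Z^{\old}$, hence in an earlier sheet. So if the edge is not inner, exactly one end is new in $Z$, and we take this end as the child. Two edges with the same child would join it to $Z^{\old}$ for the same $Z$. They would then close a cycle forbidden by (D1).
\end{proof}

\subsection{The Groups}
Take one copy of the additive group $W$ for each sheet. Let $N$ be the quotient of their free product by the following relations, for both signs: if $\gamma f(v)=\gamma'f(v')$, then $w_v^\pm$ in the copy for $\gamma f(Y)$ equals $w_{v'}^\pm$ in the copy for $\gamma'f(Y)$. Denote this element by $t_x^\pm$, where $x=\gamma f(v)$. Let $\iota_Z:W\to N$ be the homomorphism attached to the sheet $Z$.

The group $\Gamma$ acts on $N$ by permuting the copies, and $\gamma t_x^\pm\gamma^{-1}=t_{\gamma x}^\pm$. Let $\theta$ be the least residue of order $n$ in $\mathbb F_q^\times$. Let a generator $a$ of $\mathbb Z/n$ act on every copy of $W$ as multiplication by $\theta$. These two actions commute.

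\begin{Def}
$G_n:=N\rtimes(\Gamma\times\langle a\rangle)$.
\end{Def}

This group retracts onto $\langle a\rangle$. It has a presentation with generators $S$, $a$, $t_1^\pm$, $b_1,b_2,\dots$. The relations are those of $\Gamma\times\langle a\rangle$ and of $W\rtimes\langle a\rangle$, together with
$$f(v)\,t_1^\pm f(v)^{-1}=w_v^\pm\qquad(v\in Y).$$
They are recursively enumerable, uniformly in $n$. By (W2) the vectors $w_v^+$ span $W$, so $G_n$ is generated by $S$, $a$ and $t_1^\pm$.

Elements $t_x^\pm$ in a common sheet commute. Rivals behave in the opposite way.

\begin{Lemma}\label{free}
If $x$ and $x'$ are rivals at $o$, then for each sign the elements $t_x^\pm$ and $t_{x'}^\pm$ generate a free product $\mathbb Z/q*\mathbb Z/q$.
\end{Lemma}

\begin{proof}
Let $Q=\langle\sigma\rangle*\langle\sigma'\rangle$, with both factors of order $q$. It is enough to find a homomorphism $N\to Q$ with $t_x^\pm\mapsto\sigma$ and $t_{x'}^\pm\mapsto\sigma'$. We assign two values $\phi^\pm(y)\in Q$ to each vertex $y$ of $\mathcal X$. We also assign to each sheet $Z$ a homomorphism $\phi_Z$ from $W$ to one of the two factors, such that $\phi_Z(w_y^\pm)=\phi^\pm(y)$ for $y\in Z$. Together the $\phi_Z$ define the required map.

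Start with $\phi^\pm(o)=1$, $\phi^\pm(x)=\sigma$ and $\phi^\pm(x')=\sigma'$. Treat the sheets in order, using $o$ as the base vertex. When we reach $Z$, the vertices of $Z$ that already have values are those of $Z^{\old}$ and possibly $x$ or $x'$. They all lie in $D_Z$: if $x$ or $x'$ is new in $Z$, then $Z$ has depth $0$ and this vertex is adjacent to $v_Z=o$. Give the values $1$ to the other vertices of $D_Z$.

We claim that all values on $D_Z$ lie in one factor of $Q$. Granting this, (W1) provides a homomorphism $\phi_Z$ into that factor with these values. We use $\phi_Z$ to give values to the rest of $Z$.

If only $x$ or $x'$ carries nontrivial values on $D_Z$, the claim follows from Lemma \ref{rivals}. So suppose that some $y\in Z^{\old}\setminus\{x,x'\}$ has a nontrivial value, and let $U$ be the sheet in which $y$ is new. By construction $y\notin D_U$. Hence $y\notin U^-$, so the depth of $Z$ is one more than that of $U$.

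Suppose that another sheet of the same depth as $U$ meets $Z$. Then $U\cap Z$ meets $U^-$ by Lemma \ref{proj}(1), and $y\in D_U$ by Lemma \ref{shell}(1). This is false. So $U$ is the only sheet of smaller depth that meets $Z$.

It follows that every such vertex $y$ lies in this same sheet $U$. If $x$ or $x'$ belongs to $Z$, it also lies in $U$, since it lies in a sheet of depth $0$. So all nontrivial values on $D_Z$ are values of $\phi_U$. This proves the claim.
\end{proof}

Let $e_x^\pm\in\mathbb CN$ be the averaging projection of $\langle t_x^\pm\rangle$. The point of the next estimate is that the bound involves $d$ and not $|S|$.

\begin{Cor}\label{rows}
For every $o\in\Gamma$, we have in $C_r^*N$
$$\Big\|\sum_{s\in S}e^-_{os}\Big\|\le2d,\qquad\Big\|\sum_{s\in S}e^+_{os^{-1}}\Big\|\le2d.$$
\end{Cor}

\begin{proof}
In $C_r^*(\mathbb Z/q*\mathbb Z/q)$, the product of the averaging projections of the two factors has norm $2\sqrt{q-1}/q$. Indeed, this is the norm of the normalized adjacency operator of the $q$-regular Bass--Serre tree. So $\|e_x^\pm e_{x'}^\pm\|\le2/\sqrt q\le1/|S|$ for rivals $x,x'$. The norm of a sum of projections $e_i$ equals the norm of the matrix $(e_ie_j)_{i,j}$. Hence the sum over the labels of one direction has norm at most $2$, and there are $d$ directions.
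\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{The Shift Operator}
Put $H=N\rtimes\Gamma$ and $\mathcal C=\{*\}\cup X_{k_0}$. We work with matrices over $C_r^*H$ indexed by $\mathcal C$, and write $\mathsf E_{c,c'}$ for the matrix units. The regular representation of $H$ is realized on $\ell^2\Gamma\otimes\ell^2N$ by
$$\gamma(\one_x\otimes\eta)=\one_{x\gamma^{-1}}\otimes\eta,\qquad
\nu(\one_x\otimes\eta)=\one_x\otimes(x\nu x^{-1})\eta\qquad(\gamma\in\Gamma,\ \nu\in N).$$
So our matrices act faithfully on $\ell^2(\Gamma\times\mathcal C)\otimes\ell^2N$.

Write $e^\pm=e_1^\pm$. Let $P_{Z,k}$ be the averaging projection of $\iota_Z(W_k)$, and put $P=P_{f(Y),k_0}$. Define
$$V=\frac1d\sum_{s\in S}e^-s^{-1}e^+\otimes\mathsf E_{*,c(s)},\qquad
J=\frac1{|X_{k_0}|}\sum_{v,v'\in X_{k_0}}f(v)^{-1}Pf(v')\otimes\mathsf E_{v,v'}.$$
The edge from $x$ to $y=xs$ contributes the entry $e_y^-e_x^+/d$ to $V$, in row $(y,*)$ and column $(x,c(s))$. Let $\beta$ be the column with entries $|X_{k_0}|^{-1/2}f(v)^{-1}P$ for $v\in X_{k_0}$, and $0$ at $*$. Then $\beta^*\beta=P$ and $\beta\beta^*=J$.

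We compare $V$ with an exact shift. Fix the ordering of the sheets for $o=1$. For a sheet $Z=\gamma f(Y)$, let $\xi_{Z,k}\in\ell^2(\Gamma\times\mathcal C)$ be the normalized indicator function of
$$\{(\gamma f(v),v):v\in X_{k_0}\}\quad\text{if }k=k_0,\qquad
\{(x,*):x\text{ new of level $k$ in }Z\}\quad\text{if }k>k_0.$$
These sets are nonempty by (D3), and they are pairwise disjoint. So the $\xi_{Z,k}$ are orthonormal. Put
$$\Pi=\sum_{Z,k}\xi_{Z,k}\xi_{Z,k}^*\otimes P_{Z,k},\qquad
V_0=\sum_{Z,k}\xi_{Z,k+1}\xi_{Z,k}^*\otimes P_{Z,k+1}.$$
These are operators on the Hilbert space, and need not come from $C_r^*H$. On the other hand, the definition of $J$ gives exactly
$$J=\sum_Z\xi_{Z,k_0}\xi_{Z,k_0}^*\otimes P_{Z,k_0}.$$

If $x$ has level $k$ in $Z$, then $t_x^+\in\iota_Z(b_{k+1}+W_k)$. So $t_1^+$ acts as $\iota_Z(b_{k+1})$ on the subspace $\xi_{Z,k}\otimes P_{Z,k}\ell^2N$. It follows that $t_1^+$ commutes with $\Pi$, and that
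\begin{equation}\label{shift}
V_0^*V_0=\Pi e^+,\qquad V_0V_0^*=\Pi-J.
\end{equation}

\begin{Prop}\label{approx}
$\|V-V_0\|\le1/10$.
\end{Prop}

\begin{proof}
Write $V=V_{\mathrm{in}}+F_1+F_2$. Here $V_{\mathrm{in}}$ collects the inner edges, $F_1$ the edges whose child is the terminal vertex, and $F_2$ the edges whose child is the initial vertex.

By Lemma \ref{shell}(2), each row of $F_1$ has at most one nonzero entry. So $F_1^*F_1$ is diagonal. Its entry at $(x,c)$ is at most
$$\frac1{d^2}\,e_x^+\Big(\sum_{s\in S}e_{xs}^-\Big)e_x^+,$$
which has norm at most $2/d$ by Corollary \ref{rows}. The same argument applies to $F_2F_2^*$. Hence $\|F_1\|+\|F_2\|\le2\sqrt{2/d}\le2\delta$.

The operator $V_{\mathrm{in}}-V_0$ is a sum of blocks indexed by the pairs $(Z,k)$. The block for $(Z,k)$ has its columns in the support of $\xi_{Z,k}$, by (Y4), and its rows in the support of $\xi_{Z,k+1}$. So it suffices to bound each block. The entries of a block lie in $\iota_Z(\mathbb CW)$. We may therefore evaluate them at a character of $W$, which we regard as a linear functional $\omega:W\to\mathbb F_q$.

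Let $L$ be the set of $v\in L_k'$ that are new in $Z$ and satisfy $\omega(w_v^+)=0$. Let $R$ be the set of $v\in R_k'$ that are new in $Z$ and satisfy $\omega(w_v^-)=0$. The block of $V_{\mathrm{in}}$ becomes the submatrix of $A_k/d$ with columns $L$ and rows $R$. By \eqref{mix}, it is within $\delta$ of $\one_R\one_L^*/n_k$.

\emph{Case 1: $\omega\ne0$ on $W_{k+1}$.} The block of $V_0$ becomes $0$. By (W2) we have $|L|\le\delta n_k$, so $\|\one_R\one_L^*/n_k\|\le\sqrt\delta$.

\emph{Case 2: $\omega=0$ on $W_{k+1}$.} The block of $V_0$ becomes $\xi_{Z,k+1}\xi_{Z,k}^*$. Now $L$ contains every new vertex of $L_k'$. So $\lambda=|L|/n_k$ lies in $[1-3\delta,1]$, by (Y1), (D3) and Lemma \ref{shell}(1). The support of $\xi_{Z,k}$ contains $L$ and has at most $(1+\delta)n_k$ elements. Thus
$$\Big\|\frac{\one_L}{\sqrt{n_k}}-\xi_{Z,k}\Big\|^2\le\lambda+1-\frac{2\lambda}{\sqrt{1+\delta}}\le4\delta.$$
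The same holds for $R$ and $\xi_{Z,k+1}$. So $\one_R\one_L^*/n_k$ is within $4\sqrt\delta$ of $\xi_{Z,k+1}\xi_{Z,k}^*$.

Altogether $\|V-V_0\|\le3\delta+4\sqrt\delta$, which is below $1/10$ since $d>10^8$.
\end{proof}

\subsection{The Swindle}
Put $\zeta=e^{2\pi i/n}$. Multiplication by $\theta$ permutes the nontrivial characters of any $\mathbb F_q$-vector space in orbits of length $n$. Prescribing Fourier transforms orbit by orbit, we obtain elements $u\in\mathbb C\langle t_1^+\rangle$ and $u'\in\iota_{f(Y)}(\mathbb CW_{k_0})$ with
\begin{align*}
u^*u=uu^*&=1-e^+,& aua^{-1}&=\zeta u,\\
u'^*u'=u'u'^*&=1-P,& au'a^{-1}&=\zeta u'.
\end{align*}
We let $u$ and $a$ act as scalar matrices indexed by $\mathcal C$. Put
$$T=\begin{pmatrix}1+2V&0\\2u&1+2V^*\end{pmatrix},\qquad
Q_1=\begin{pmatrix}1&0\\0&1-J\end{pmatrix},\qquad
Q_2=\begin{pmatrix}1-J&0\\0&1\end{pmatrix}.$$

\begin{Lemma}\label{invert}
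$Q_2TQ_1$ is invertible from the range of $Q_1$ to the range of $Q_2$.
\end{Lemma}

\begin{proof}
Define $T_0$ like $T$, with $V_0$ in place of $V$. Then $\|T-T_0\|\le1/5$. So it suffices to show that $Q_2T_0Q_1$ has an inverse of norm at most $3$. The projection $\Pi\oplus\Pi$ commutes with $T_0$, $Q_1$ and $Q_2$.

On the kernel of $\Pi\oplus\Pi$, our operator is $\left(\begin{smallmatrix}1&0\\2u&1\end{smallmatrix}\right)$. Its inverse has norm at most $3$.

On the range of $\Pi\oplus\Pi$, it is $Q_2Q_1+2\mathcal U$, where
$$\mathcal U=\begin{pmatrix}V_0&0\\u\Pi&V_0^*\end{pmatrix}.$$
Since $V_0=V_0e^+$, we have $V_0u=V_0u^*=0$. With \eqref{shift}, this gives
$$\mathcal U^*\mathcal U=\Pi\oplus(\Pi-J),\qquad\mathcal U\mathcal U^*=(\Pi-J)\oplus\Pi.$$
So $\mathcal U$ is a unitary between the two spaces in question. As $\|Q_2Q_1\|\le1$, the operator $Q_2Q_1+2\mathcal U$ has an inverse of norm at most $1$.
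\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The assertions about generators, relations and the retraction were proved in Section 4.

By Lemma \ref{invert}, the polar decomposition of $Q_2TQ_1$ gives a partial isometry from $Q_1$ to $Q_2$. It is a matrix over $C_r^*H\subseteq C_r^*G_n$. The element $a$ commutes with $V$ and $J$, and $aua^{-1}=\zeta u$. So $\widetilde a=a\oplus\zeta^{-1}a$ commutes with $T$, $Q_1$ and $Q_2$, and hence with this partial isometry.

For $j\in\mathbb Z/n$, let $p_j$ be the spectral projection of $a$ for the eigenvalue $\zeta^j$. The corresponding spectral projection of $\widetilde a$ is $p_j\oplus p_{j+1}$. Therefore, in $K_0(C_r^*G_n)$,
$$[Q_1(p_j\oplus p_{j+1})]=[Q_2(p_j\oplus p_{j+1})],\qquad\text{that is,}\qquad[Jp_{j+1}]=[Jp_j].$$
The entries of $\beta$ commute with $a$, so $[Pp_{j+1}]=[Pp_j]$. Also $u'p_j=p_{j+1}u'$, which gives $[(1-P)p_{j+1}]=[(1-P)p_j]$. Adding, we get $[p_{j+1}]=[p_j]$ for all $j$. Since $p_0=p_a$ and $\sum_jp_j=1$, we conclude that $n[p_a]=[1]$.
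\end{proof}

\section{Finitely Presented Groups}

An injective homomorphism of groups induces a unital homomorphism of reduced $C^*$-algebras. So the relation in Theorem \ref{main} holds in every group that contains $G_n$.

By Higman's embedding theorem \cite{Hi}, \cite[Chapter IV]{LS}, there is a finitely presented group $U$ that contains every countable group with a recursively enumerable presentation. We pass to an ascending HNN extension, as in \cite{BDM}, to handle the torsion of $U$ itself.

\begin{proof}[Proof of Theorem \ref{fp}]
Let $H$ be finitely presented, and put $K=U\times H$. Enumerate the pairs $(w,n)$ such that $n\ge2$ and $w$ is a word with $w^n=1$ in $K$. For each pair, adjoin to $K$ a copy of $G_n$ together with the relation $a=w$. The resulting group $K'$ has a recursively enumerable presentation.

The maps $G_n\to\langle a\rangle\to\langle w\rangle$ define a retraction $K'\to K$, so $K$ embeds in $K'$. The same is true if one pair is omitted. If $w$ has order exactly $n$, then $K'$ is the free product of the group obtained by omitting $(w,n)$ and of $G_n$, amalgamated over $\mathbb Z/n$. So this copy of $G_n$ embeds in $K'$. It follows that
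\begin{equation}\label{killed}
\operatorname{order}(g)\cdot[p_g]=[1]\quad\text{in }K_0(C_r^*K')\quad\text{for all }g\in K^{fin}.
\end{equation}

Choose an embedding $K'\to U$, and pair it with the composition $K'\to K\to H$. This gives an embedding $\Phi:K'\to K$. Put
$$G=\langle K,\ z\mid zgz^{-1}=\Phi(g)\text{ for }g\in K\rangle.$$
This HNN extension is finitely presented. The map $\Phi|_K$ preserves the $H$-coordinate, so the projection $K\to H$ extends to a retraction $G\to H$ with $z\mapsto1$.

Every element of finite order in $G$ is conjugate to some $g\in K$, and hence to $\Phi(g)$. Applying the embedding $\Phi:K'\to K\subseteq G$ to \eqref{killed} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cons}]
(1) Apply Theorem \ref{fp} to Houghton's group $H$ on three rays. It is finitely presented \cite{Br}, and it is an extension of $\mathbb Z^2$ by the finitary symmetric group. So it is amenable and has elements of all finite orders. By \cite[Theorem 1.4]{WY}, for an amenable group the projections attached to nontrivial elements of distinct finite orders are linearly independent. Hence $K_0^{fin}(C^*H)$ has infinite rank. The retraction shows that it injects into $K_0^{fin}(C^*G)$, so $\rank K_0^{fin}(C^*G)=\mathcal F_G=\infty$.

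On the other hand, $K_0^{fin}(C_r^*G)\otimes\mathbb Q$ is spanned by $[1]$, which the canonical trace detects. So it has rank one, and Theorem \ref{sub} gives $\mathcal F_G^{sub}=1$.

(2) Bartholdi and Erschler \cite[Theorem E]{BE} proved that every countable group embeds in a finitely generated group of non-uniform exponential growth. In such a group, the infimum of $\lim_r|B_r|^{1/r}$ over all finite generating sets is $1$. Apply this to $G_2$.

(3) Suppose $G\supseteq G_n$. Let $y\in K_0^G(\underline EG)$ be induced from the virtual representation $n\cdot(\text{trivial})-(\text{regular})$ of $\langle a\rangle$. Both assembly maps send $y$ to $n[p_a]-[1]$. In $K_0(C_r^*G)$ this class is zero. In $K_0(C^*G)$ the trivial representation sends it to $n-1\ne0$, so $y$ has infinite order. The group $U$ is a finitely presented example.
\end{proof}

\end{document}
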